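\documentclass{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\newcommand{\ind}{\operatorname{ind}}
\newcommand{\md}{\operatorname{md}}
\newcommand{\SP}{\operatorname{SP}}
\newcommand{\Spin}{\operatorname{Spin}}
\newcommand{\SO}{\operatorname{SO}}

\begin{document}
\title[Splitting fields of quadratic forms]{Splitting fields of quadratic forms, valuations,\\
and the Borsuk--Ulam theorem.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the least degree of a splitting field of a quadratic form is not bounded
by any function of the greatest common divisor of the degrees of its splitting fields.
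For every prime $\ell\geq 29$ we construct a form for which these two numbers are $4\ell$ and $4$.
Consequently, a zero-cycle of degree $4$ on a torsor under a split spin group gives no bound,
independent of the rank, for the least degree of a closed point.
\end{abstract}
\maketitle

\section{Introduction.}

Let $F$ be a field of characteristic different from $2$ and let $q$ be a non-degenerate
quadratic form of even dimension over $F$. A finite extension $M/F$ is called a
{\it splitting field} of $q$ if $q_M$ is hyperbolic. There are two ways to measure how far
$q$ is from being split, the {\it index} and the {\it minimal degree}:
\begin{equation}
\ind(q)=\gcd_M\,[M:F],\qquad \md(q)=\min_M\,[M:F],
\end{equation}
where $M$ runs over the splitting fields. One can split $q$ by adjoining square roots, so the
index is a power of $2$. It does not change under extensions of $F$ of odd degree.
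By Springer's theorem \cite{spr}, $\ind(q)=1$ implies $\md(q)=1$.

The same two numbers are defined for a torsor under any linear algebraic group $G$. They are
the least positive degree of a zero-cycle and the least degree of a closed point. For $G=PGL_n$ they
coincide, since both are the Schur index of a central simple algebra. Extending a question of
Serre \cite{se} on zero-cycles of degree $1$, Totaro \cite{to} asked whether a homogeneous
variety under a connected group that has a zero-cycle of degree $d$ must have a closed point of degree
dividing $d$. For torsors the answer is positive in a number of cases of small rank
\cite{gh}, \cite{bp}. It is negative for some homogeneous varieties with non-trivial stabilizers,
by Florence \cite{fl} and Parimala \cite{pa}, and for torsors under some non-split groups, by
Gordon-Sarney and Suresh \cite{gs}. These counterexamples do not concern torsors under split groups,
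and in particular they say nothing about splitting fields of quadratic forms.

Even if the two numbers differ, one may hope that the first controls the second. This leads to the
weakest uniform version of Totaro's question for quadratic forms:
{\it is there a function $f$ such that $\md(q)\leq f(\ind(q))$ for all $q$?}
The difficulty is that the usual lower bounds for degrees of splitting fields come from Chow groups,
from cohomological invariants, or from a single valuation. They persist over extensions of odd
degree, so they are lower bounds for the index.

We show that there is no such function. For every $s\geq 2$ and every odd prime $\ell$ we
write down in \ref{the_form} a form $q$ of index $2^s$ that has a splitting field of degree $2^s\ell$.
Our main result \ref{main} states that each splitting field of degree prime to $\ell$ has degree at least
$2^{1+\sqrt{\ell}}$ if $s=2$, and at least $2^{(s-2)\ell+2}$ if $s\geq 3$. It follows that
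\begin{equation}
\ind(q)=2^s,\qquad \md(q)=2^s\ell
\end{equation}
whenever $s\geq 3$ or $\ell\geq 29$. The field $F$ can be taken to be a rational function field
over ${\bf C}$. In \ref{torsors} we obtain the same conclusion for torsors under all split simple groups
of types $B$ and $D$ of large rank. So for these groups no relaxation of the degree in
Totaro's question by a function of $d$ can give a positive answer. The only value of the index for
which we leave the question open is $2$.

The proof uses all monomial valuations of a rational function field at once. Each extension of such a
valuation to a splitting field gives a small subspace of a vector space over ${\bf F}_2$
(\ref{valuation}), and this subspace has to single out a few of $\ell$ cyclically permuted blocks of variables
(\ref{has_critical}). A Borsuk--Ulam theorem for multivalued maps (\ref{bu}) produces a valuation, not far from being
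generic, at which every block is singled out. A dimension count (\ref{count}) then shows that the splitting field is large.

Estimating splitting fields by means of one monomial valuation, or of a finite abelian subgroup,
is a well-known technique; see Reichstein and Youssin \cite{ry}. The study of all real valuations
of a function field as a polyhedral object goes back to Bieri and Groves \cite{bg}. The combination of a covering
argument with points in general position is familiar from proofs of Kneser's conjecture, such as \cite{gr}.

\section{The forms.}

Fix a field $k$ of characteristic different from $2$, an odd prime $\ell$, and an integer $s\geq 2$.
Set $I={\bf Z}/\ell{\bf Z}$ and let $\Gamma=\langle\gamma\rangle$ be a cyclic group of order $\ell$.
By a {\it word} we mean a family $\varepsilon=(\varepsilon_i)_{i\in I}$ of non-empty subsets of
$\{1,\dots,s\}$. The group $\Gamma$ acts on words by $(\gamma\varepsilon)_{i+1}=\varepsilon_i$.

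Let $K$ be the field of rational functions over $k$ in the variables $x_{i,j}$
($i\in I$, $1\leq j\leq s$) and $z_{\varepsilon}$ (one for each word). Let $\Gamma$ act on $K$ by
$$\gamma x_{i,j}=x_{i+1,j},\qquad \gamma z_{\varepsilon}=z_{\gamma\varepsilon},$$
and set $F=K^{\Gamma}$. Thus $K/F$ is cyclic of degree $\ell$. For $J\subseteq\{1,\dots,s\}$ write
$x_{i,J}=\prod_{j\in J}x_{i,j}$. Denote by $\Omega$ the set of pairs $\omega=(\varepsilon,U)$, where $\varepsilon$
is a word and $U\subseteq I$, and set
\begin{equation}
a_{\omega}=z_{\varepsilon}\prod_{i\in U}(-x_{i,\varepsilon_i}),\qquad
\tilde q(X)=\sum_{\omega\in\Omega}a_{\omega}X_{\omega}^2,\quad X\in K^{\Omega}.
\end{equation}
In other words, $\tilde q$ is a sum of scaled $\ell$-fold Pfister forms:
\begin{equation}\label{pfister}
\tilde q=\mathop{\perp}_{\varepsilon}\ z_{\varepsilon}\bigotimes_{i\in I}\langle 1,-x_{i,\varepsilon_i}\rangle .
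\end{equation}
With the action $\gamma(\varepsilon,U)=(\gamma\varepsilon,U+1)$ on $\Omega$ we have
$\gamma a_{\omega}=a_{\gamma\omega}$. Hence the semilinear action
$(\gamma X)_{\gamma\omega}=\gamma(X_{\omega})$ on $K^{\Omega}$ satisfies $\tilde q(\gamma X)=\gamma\tilde q(X)$.

\begin{definition}\label{the_form}
We denote by $q=q_{s,\ell}$ the restriction of $\tilde q$ to the $F$-space of $\Gamma$-fixed vectors in $K^{\Omega}$.
\end{definition}

By Galois descent, $q$ is a quadratic form over $F$ of dimension $(2^{s+1}-2)^{\ell}$, and $q_K\cong\tilde q$.

\begin{remark}
For $k={\bf C}$ the field $F$ is purely transcendental over ${\bf C}$. Indeed, after a linear change of variables
$\Gamma$ acts diagonally, and $F$ is generated by a basis of the lattice of invariant Laurent monomials in the new variables.
\end{remark}

\begin{proposition}\label{upper}
The form $q$ has trivial discriminant and trivial Clifford invariant. It has a separable splitting field
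of degree $2^s\ell$, and $\ind(q)$ divides $2^s$.
\end{proposition}
\begin{proof}
Since $\ell\geq 3$, both invariants are trivial for the form (\ref{pfister}). They lie in groups of
exponent $2$ on which restriction to the odd degree extension $K$ is injective, so they are trivial for $q$.
Over $K(\sqrt{x_{0,1}},\dots,\sqrt{x_{0,s}})$ each factor $\langle 1,-x_{0,\varepsilon_0}\rangle$ in (\ref{pfister})
is hyperbolic. This field has degree $2^s\ell$ over $F$. Finally, $\ind(q)$ is a power of $2$ dividing $2^s\ell$.
\end{proof}

\section{Pairing subspaces and critical sets.}

Let $\Lambda$ be the lattice of exponents of Laurent monomials in the variables $x_{i,j},z_{\varepsilon}$,
and write $t^{\lambda}$ for the monomial with exponent $\lambda\in\Lambda$. The group $\Gamma$ permutes the standard
basis of $\Lambda$. Set $V=\Lambda/2\Lambda$, and denote by a bar the class in $V$ of an exponent or of a monomial.
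Define $\lambda_{\omega}\in\Lambda$ by $a_{\omega}=\pm t^{\lambda_{\omega}}$.

\begin{definition}
We say that a subspace $S\subseteq V$ is {\it pairing} if $\Omega$ can be partitioned into pairs $\{\omega,\omega'\}$
such that $\bar\lambda_{\omega}-\bar\lambda_{\omega'}\in S$.
\end{definition}

Let $P_i\subseteq V$ be the span of $\bar x_{i,1},\dots,\bar x_{i,s}$. The words correspond bijectively to the
families of non-zero vectors $p_i\in P_i$, by $p_i=\bar x_{i,\varepsilon_i}$. For $T\subseteq I$ and a subspace $S\subseteq V$ set
$$P_T=\bigoplus_{i\in T}P_i,\qquad \rho_S(T)=\dim\,(P_T+S)/S=s|T|-\dim(S\cap P_T).$$

\begin{definition}
A set $T\subseteq I$ is {\it critical} for $S$ if $\rho_S(T)<|T|$, while $\rho_S(T')\geq|T'|$ for all proper subsets $T'\subset T$.
\end{definition}

A critical set $T$ is non-empty, and the formula for $\rho_S(T)$ gives
\begin{equation}\label{size}
\dim S\geq (s-1)|T|+1\geq s.
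\end{equation}

\begin{example}
The set $\{i\}$ is critical for $S$ if and only if $P_i\subseteq S$. If $S$ is a hyperplane in $P_i\oplus P_j$ that
contains neither summand, then $\{i,j\}$ is critical for $S$.
\end{example}

We need Rado's theorem \cite{ra} in the following form. Suppose that a finite family of subspaces of a vector space
is such that the sum of any $n$ of them has dimension at least $n$, for every $n$. Then one can choose a vector in
each subspace so that the chosen vectors are linearly independent.

\begin{lemma}\label{has_critical}
A pairing subspace $S$ with $\dim S\leq(s-1)\ell$ has a critical set. Every pairing subspace has dimension at least $s$.
\end{lemma}
\begin{proof}
Set $n=(s-1)\ell$; then $n\geq 3$ and $n\geq s$. By (\ref{size}) the second assertion follows from the first.
Assume that $S$ is pairing and has no critical set. We have to show that $\dim S>n$.

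We have $\rho_S(T)\geq|T|$ for all $T$, since a minimal set violating this inequality would be critical. By Rado's theorem there are
$p_i\in P_i$, $i\in I$, that are independent modulo $S$. Choose a linear function on $\bigwedge^{\ell}(V/S)$
that does not vanish on their exterior product. It defines a non-zero multilinear form on $\prod_i P_i$.
A non-zero linear form on $P_i$ is non-zero at $2^{s-1}$ points, so by induction on the number of arguments
our multilinear form is non-zero at $2^n$ points or more. Hence there are at least $2^n$ words $\varepsilon$ for which the
vectors $\bar x_{i,\varepsilon_i}$ are independent modulo $S$.

For such a word, two different elements $(\varepsilon,U)$ and $(\varepsilon,U')$ cannot form a pair.
So $(\varepsilon,\emptyset)$ is paired with some $(\varepsilon',U')$, where $\varepsilon'\neq\varepsilon$.
Let $S'$ be the image of $S$ in $V/P_I$; the latter space has basis $\bar z_{\varepsilon}$.
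Join two different words $\varepsilon,\varepsilon'$ by an edge if $\bar z_{\varepsilon}-\bar z_{\varepsilon'}\in S'$.
We have shown that this graph has at least $2^n$ non-isolated vertices. A spanning forest therefore has at least $2^{n-1}$ edges,
and its edges give independent vectors of $S'$. Thus $\dim S\geq 2^{n-1}>n$.
\end{proof}

\begin{lemma}\label{count}
Let $R\subseteq V$ be a subspace and let $m\geq 2$. Assume that every $i\in I$ belongs to a critical set of some subspace
$S\subseteq R$, depending on $i$, with $\dim S\leq m$. Then
$$\dim R\geq (s-1)\ell+\frac{(s-1)\ell}{m-1}.$$
\end{lemma}
\begin{proof}
Let $U$ be a proper subset of $I$. Take $i\notin U$, and take $S\subseteq R$ with a critical set $T\ni i$ as in the hypothesis. The natural map
$$(P_T+S)/(P_{T\cap U}+S)\longrightarrow (P_{T\cup U}+R)/(P_U+R)$$
is surjective, and $T\cap U$ is a proper subset of $T$. Therefore
$$\rho_R(T\cup U)-\rho_R(U)\leq\rho_S(T)-\rho_S(T\cap U)\leq |T|-1-|T\cap U|=|T\setminus U|-1.$$
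So replacing $U$ by $T\cup U$ increases $|U|-\rho_R(U)$ by at least $1$. By (\ref{size}) it increases $|U|$ by at most
$(m-1)/(s-1)$. Start from $U=\emptyset$ and repeat this step until $U=I$. At least $(s-1)\ell/(m-1)$ steps are needed, whence
$$\ell-\rho_R(I)\geq\frac{(s-1)\ell}{m-1}.$$
It remains to use $\dim R\geq\dim(R\cap P_I)=s\ell-\rho_R(I)$.
\end{proof}

\section{Monomial valuations.}

Set $W={\rm Hom}(\Lambda,{\bf R})$. Each $w\in W$ defines a valuation $v_w$ of $K$, given on non-zero Laurent polynomials by
$$v_w\Bigl(\sum c_{\lambda}t^{\lambda}\Bigr)=\min\{w(\lambda)\mid c_{\lambda}\neq 0\}.$$
Its value group is $w(\Lambda)$, and for fixed $g\in K^*$ the number $v_w(g)$ depends continuously on $w$.
The group $\Gamma$ acts on $W$ by $\gamma w=w\circ\gamma^{-1}$, and $v_{\gamma w}=v_w\circ\gamma^{-1}$.
We denote by $r(w)$ the rank of the kernel of $w$ in $\Lambda$. The points with $r(w)=0$ are dense in $W$.

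Throughout this section $E/K$ is a field extension of finite degree $d$ such that $\tilde q_E$ is hyperbolic.
Choose a totally isotropic subspace $L\subseteq E^{\Omega}$ of dimension $|\Omega|/2$. Let $p_B$ be its Pl\"ucker
coordinates, where $B\subset\Omega$ and $|B|=|\Omega|/2$. Fix a finite set $\Phi\subset E^*$ that contains all ratios
of non-zero Pl\"ucker coordinates of $L$.

\begin{definition}\label{S(w,u)}
For $w\in W$ and $u=(u_f)\in{\bf R}^{\Phi}$, let $S(w,u)\subseteq V$ be the span of the vectors
$\bar\lambda_{\omega}-\bar\lambda_{\omega'}$, taken over all $\omega,\omega'\in\Omega$ such that
$$w(\lambda_{\omega}-\lambda_{\omega'})=2u_f\quad\text{for some } f\in\Phi.$$
\end{definition}

\begin{proposition}\label{valuation}
Let $v:E^*\to{\bf R}$ be a valuation extending $v_w$, and set $u=(v(f))_{f\in\Phi}$. Let $2^{\nu}$ be the largest power of $2$ dividing
the ramification index of $v$ over $v_w$. Then:

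{\bf 1.} The subspace $S(w,u)$ is pairing.

{\bf 2.} $\dim S(w,u)\leq r(w)+\nu$.
\end{proposition}
\begin{proof}
{\bf 1.} Among the sets $B$ with $p_B\neq 0$ choose one that minimizes
$2v(p_B)+\sum_{\omega\in B}v(a_{\omega})$, and set $B'=\Omega\setminus B$. In terms of the standard basis $e_{\omega}$ of $E^{\Omega}$,
the space $L$ has a basis
$$e_{\omega}+\sum_{\omega'\in B'}c_{\omega'\omega}e_{\omega'}\quad(\omega\in B),\qquad
c_{\omega'\omega}=\pm\, p_{(B\setminus\{\omega\})\cup\{\omega'\}}/p_B .$$
By the choice of $B$, the quantities
$$h(\omega',\omega)=2v(c_{\omega'\omega})+v(a_{\omega'})-v(a_{\omega})$$
are non-negative (we put $v(0)=\infty$). Let $c$ be the matrix $(c_{\omega'\omega})$, and let $a_B$, $a_{B'}$ be the diagonal matrices
of the coefficients of $\tilde q$ indexed by $B$, $B'$. Since $L$ is totally isotropic, $c^{\top}a_{B'}c=-a_B$. Taking determinants, we get
$$2v(\det c)+\sum_{\omega'\in B'}v(a_{\omega'})-\sum_{\omega\in B}v(a_{\omega})=0.$$
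Some term in the expansion of $\det c$ has value at most $v(\det c)$. For the corresponding bijection $\pi:B\to B'$ we have
$\sum_{\omega}h(\pi\omega,\omega)\leq 0$, so $h(\pi\omega,\omega)=0$ for every $\omega\in B$. This means that $c_{\pi\omega,\omega}\neq 0$ and
$w(\lambda_{\omega}-\lambda_{\pi\omega})=2v(c_{\pi\omega,\omega})$. Up to sign, $c_{\pi\omega,\omega}$ lies in $\Phi$.
So the pairs $\{\omega,\pi\omega\}$ form the required partition.

{\bf 2.} Set $\Delta=w(\Lambda)$ and $\Delta'=v(E^*)$. The index of $\Delta$ in $\Delta'$ is the ramification index, so these are free abelian groups
of the same finite rank. By definition, $S(w,u)$ lies in the kernel of the composition
$$\Lambda/2\Lambda\longrightarrow\Delta/2\Delta\longrightarrow\Delta'/2\Delta'.$$
The first map is surjective, with kernel of dimension $r(w)$. The second is a map between spaces of equal dimension,
and its cokernel is a quotient of $\Delta'/\Delta$. So its kernel has dimension at most $\nu$.
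\end{proof}

\begin{corollary}\label{index}
$\ind(q)=2^s$.
\end{corollary}
\begin{proof}
Let $M$ be a splitting field of $q$ and let $E=MK$. Since $K/F$ is Galois of prime degree, $d=[E:K]$ equals $[M:F]$ or $[M:F]/\ell$.
Take $w$ with $r(w)=0$. By Proposition \ref{valuation} and Lemma \ref{has_critical}, every extension of $v_w$ to $E$ has
ramification index divisible by $2^s$. Now $d$ is the sum, over these extensions, of the degrees of the corresponding extensions of henselizations.
By Ostrowski's theorem each of these degrees is divisible by the ramification index (see \cite[Appendix~A]{tw}).
Hence $2^s$ divides $[M:F]$, and Proposition \ref{upper} completes the proof.
\end{proof}

We now let $w$ vary. For a topological space $Y$ denote by $\SP^d(Y)$ the quotient of $Y^d$ by the symmetric group.
Its points are the multisets of $d$ points of $Y$.

\begin{definition}
For $w\in W$, extend $v_w$ to a real valuation $\bar v$ of an algebraic closure $\bar K$ of $K$. Let
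$\mu(w)\in\SP^d({\bf R}^{\Phi})$ consist of the points $(\bar v(\iota f))_{f\in\Phi}$, where $\iota$ runs over the $K$-embeddings
$E\to\bar K$. Each embedding is counted with multiplicity equal to the inseparable degree of $E/K$.
\end{definition}

Note that Proposition \ref{valuation} applies to each $u\in\mu(w)$, with $v=\bar v\circ\iota$ and $2^{\nu}\leq d$.

\begin{proposition}\label{continuous}
The multiset $\mu(w)$ does not depend on $\bar v$, and the map $\mu:W\to\SP^d({\bf R}^{\Phi})$ is continuous.
Assume that the action of $\Gamma$ on $K$ extends to an action on $E$ that preserves $\Phi$. Then $\mu$ is equivariant
for the action $(\gamma u)_f=u_{\gamma^{-1}f}$ on ${\bf R}^{\Phi}$.
\end{proposition}
\begin{proof}
For $n\in{\bf Z}^{\Phi}$ consider the linear form $u\mapsto\sum n_fu_f$. A finite multiset in ${\bf R}^{\Phi}$ is determined by its images
under these forms, because on any finite set one of them is injective.

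The image of $\mu(w)$ under the form given by $n$ consists of the values of $\bar v$ at the roots of the characteristic polynomial
$\sum_j c_jX^{d-j}$ of $g=\prod f^{n_f}$ over $K$. Here $c_0=1$ and $c_d\neq 0$. These values are the slopes, with multiplicities, of the
Newton polygon of the points $(j,v_w(c_j))$, $c_j\neq 0$. They are independent of $\bar v$ and continuous in $w$.
So $\mu(w)$ is independent of $\bar v$. If $w_h\to w$, then the sequence $\mu(w_h)$ is bounded, and each of its limit points has the
same images as $\mu(w)$. Hence $\mu(w_h)\to\mu(w)$.

Finally, the characteristic polynomial of $\gamma^{-1}g$ has coefficients $\gamma^{-1}c_j$, and
$v_w(\gamma^{-1}c_j)=v_{\gamma w}(c_j)$. So $\gamma\mu(w)$ and $\mu(\gamma w)$ have the same images, and therefore are equal.
\end{proof}

\section{Two lemmas on the join.}

Let $Z$ be the join of $\ell$ copies of the discrete space $\Gamma$, with the diagonal action of $\Gamma$.
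Its points are the formal sums $\tau_1g_1+\dots+\tau_{\ell}g_{\ell}$, where $g_h\in\Gamma$, $\tau_h\geq 0$ and $\sum\tau_h=1$.
This is an $(\ell-2)$-connected simplicial complex of dimension $\ell-1$.

\begin{lemma}\label{generic}
There is a continuous equivariant map $\alpha:Z\to W$ such that $r(w)\leq\ell-1$ for all $w\in\alpha(Z)$.
\end{lemma}
\begin{proof}
Choose $w_1,\dots,w_{\ell}\in W$ so that all their values on the standard basis of $\Lambda$, taken together, are algebraically independent
over ${\bf Q}$. Set $\alpha(\sum\tau_hg_h)=\sum\tau_h\,g_hw_h$. Assume that this linear function vanishes on linearly independent elements
$\lambda_1,\dots,\lambda_{\ell}$ of $\Lambda$. Then the $\ell\times\ell$ matrix with entries $(g_hw_h)(\lambda_j)$ is singular.
Since the $\lambda_j$ are independent, its determinant is a non-zero integer polynomial in the coordinates of
$g_1w_1,\dots,g_{\ell}w_{\ell}$. These coordinates are a permutation of those of $w_1,\dots,w_{\ell}$, and we get a contradiction.
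\end{proof}

Denote by $\Sigma$ the unit sphere in the space $\{y\in{\bf R}^I\mid\sum y_i=0\}$. It has dimension $\ell-2$.
Since $\ell$ is prime, the action of $\Gamma$ on $\Sigma$ by cyclic shifts is free.
For $d=1$ the next lemma is a case of Dold's form \cite{do2} of the Borsuk--Ulam theorem, and the usual cohomological proof extends to our situation.

\begin{lemma}\label{bu}
If $d$ is prime to $\ell$, then there is no continuous equivariant map $Z\to\SP^d(\Sigma)$.
\end{lemma}
\begin{proof}
Set $n=\ell-2\geq 1$ and $Y=\SP^d(\Sigma)$. A base point gives inclusions $\Sigma\subseteq Y\subseteq\SP^{\infty}(\Sigma)$.
By the Dold--Thom theorem \cite{dt}, $\SP^{\infty}(\Sigma)$ is a $K({\bf Z},n)$, and the inclusion of $\Sigma$ generates its $n$-th homotopy group.
By a theorem of Steenrod (see \cite{do1}), the inclusion of $Y$ is injective on integral homology. Hence $Y$ has no reduced homology below degree $n$,
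and $H_n(Y;{\bf Z})\cong{\bf Z}$ is generated by the class of $\Sigma$. The diagonal map $\delta:\Sigma\to\Sigma^d\to Y$ is equivariant, and it takes
the fundamental class to $d$ times this generator. From now on we use cohomology with coefficients in ${\bf F}_{\ell}$. Then
$\delta^*:H^n(Y)\to H^n(\Sigma)$ is an isomorphism of one-dimensional spaces, on which $\Gamma$ necessarily acts trivially.

Consider the Serre spectral sequences of the Borel constructions for $\Sigma$, $Y$ and $Z$. As the action on $\Sigma$ is free,
$H^{n+1}_{\Gamma}(\Sigma)=H^{n+1}(\Sigma/\Gamma)=0$. So the transgression $H^n(\Sigma)\to H^{n+1}(B\Gamma)$ is surjective.
By naturality with respect to $\delta$, the transgression $H^n(Y)\to H^{n+1}(B\Gamma)$ is also surjective. Thus the map
$H^{n+1}(B\Gamma)\to H^{n+1}_{\Gamma}(Y)$ is zero.

If there were an equivariant map $Z\to Y$, then the map $H^{n+1}(B\Gamma)\to H^{n+1}_{\Gamma}(Z)$ would be zero too.
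But it is injective, because $Z$ is $n$-connected, and $H^{n+1}(B\Gamma)\neq 0$.
\end{proof}

\section{Degrees of splitting fields.}

Set
\begin{equation}
b=b(s,\ell)=
\begin{cases}
1+\lceil\sqrt{\ell}\,\rceil, & s=2,\\
(s-2)\ell+2, & s\geq 3.
\end{cases}
\end{equation}

\begin{theorem}\label{main}
Let $s\geq 2$, let $\ell$ be an odd prime, and let $q=q_{s,\ell}$. Then:

{\bf 1.} $\ind(q)=2^s$, and $q$ has a splitting field of degree $2^s\ell$.

{\bf 2.} Every splitting field of $q$ of degree less than $2^b$ has degree divisible by $2^s\ell$.

{\bf 3.} If $s\geq 3$ or $\ell\geq 29$, then $\md(q)=2^s\ell$.
\end{theorem}
\begin{proof}
{\bf 1.} This is Corollary \ref{index} together with Proposition \ref{upper}.

{\bf 2.} In view of {\bf 1}, we have to exclude a splitting field $M$ whose degree $d$ is prime to $\ell$ and less than $2^b$.
Assume that there is one. Then $E=M\otimes_FK$ is a field of degree $d$ over $K$, the form $\tilde q_E$ is hyperbolic, and $\Gamma$ acts on $E$
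through the second factor. We apply the constructions of Section 4 to $E$, with a $\Gamma$-stable set $\Phi$.

Set $m=b-1$; then $2\leq m\leq(s-1)\ell$. Since $d<2^{m+1}$, Proposition \ref{valuation} shows that for all $w\in W$ and $u\in\mu(w)$
the subspace $S(w,u)$ is pairing and
\begin{equation}\label{bound}
\dim S(w,u)\leq r(w)+m.
\end{equation}

For $i\in I$ let $C_i\subseteq W\times{\bf R}^{\Phi}$ be the set of points $(w,u)$ such that $i$ belongs to a critical set of some subspace
$S\subseteq S(w,u)$ with $\dim S\leq m$. By Definition \ref{S(w,u)}, for a fixed $S$ the condition $S\subseteq S(w,u)$ defines a finite union of
linear subspaces of $W\times{\bf R}^{\Phi}$. So $C_i$ is closed. We have $S(\gamma w,\gamma u)=\gamma S(w,u)$ and $\gamma P_i=P_{i+1}$, hence
$\gamma C_i=C_{i+1}$. We claim that
\begin{equation}\label{cover}
(w,u)\in\bigcup_{i\in I}C_i\quad\text{for all } w\in W,\ u\in\mu(w).
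\end{equation}
If $r(w)=0$, this follows from (\ref{bound}) and Lemma \ref{has_critical}. Such $w$ are dense, $\mu$ is continuous, and the union is closed,
so (\ref{cover}) holds for all $w$. In particular, the sets $C_i$ are non-empty.

The standard Euclidean metric on $W\times{\bf R}^{\Phi}$ is $\Gamma$-invariant. Consider the continuous equivariant map
$$\psi:W\times{\bf R}^{\Phi}\to{\bf R}^I,\qquad \psi(w,u)_i={\rm dist}\bigl((w,u),C_i\bigr).$$
Where $\psi(w,u)$ is not a constant vector, we subtract the mean of its coordinates and normalize, and obtain a point $\psi'(w,u)\in\Sigma$.
Let $\alpha$ be the map of Lemma \ref{generic}. If $\psi'(w,u)$ were defined for all $w\in\alpha(Z)$ and $u\in\mu(w)$, then by Proposition \ref{continuous}
$$\zeta\longmapsto\{\psi'(\alpha(\zeta),u)\mid u\in\mu(\alpha(\zeta))\}$$
would be a continuous equivariant map $Z\to\SP^d(\Sigma)$. This is impossible by Lemma \ref{bu}.
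So there are $w\in\alpha(Z)$ and $u\in\mu(w)$ such that the distances from $(w,u)$ to all the $C_i$ are equal.
By (\ref{cover}) they are zero, that is, $(w,u)$ lies in every $C_i$.

Hence Lemma \ref{count} applies to $R=S(w,u)$. On the other hand, $r(w)\leq\ell-1$. Together with (\ref{bound}) this gives
\begin{equation}\label{final}
m+\ell-1\ \geq\ (s-1)\ell+\frac{(s-1)\ell}{m-1}.
\end{equation}
For $s=2$ the inequality (\ref{final}) says that $(m-1)^2\geq\ell$, whereas $m-1=\lceil\sqrt{\ell}\,\rceil-1<\sqrt{\ell}$.
For $s\geq 3$ its left side is equal to $(s-1)\ell$. In both cases we have a contradiction.

{\bf 3.} By {\bf 1} and {\bf 2} it is enough to check that $2^b\geq 2^s\ell$. For $s\geq 3$ we have
$2^{b-s}=2^{(s-2)(\ell-1)}\geq 2^{\ell-1}>\ell$. For $s=2$ and $\ell\geq 29$ set $c=\lceil\sqrt{\ell}\,\rceil\geq 6$; we need $2^c\geq 2\ell$.
If $c=6$, then $\ell$ is $29$ or $31$ and this is true. If $c\geq 7$, then $2^c>2c^2\geq 2\ell$.
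\end{proof}

\begin{corollary}\label{no_function}
For each $s\geq 2$, the minimal degree is unbounded on the class of quadratic forms of index $2^s$ over rational function fields over ${\bf C}$.
In particular, there is no function $f$ such that $\md(q)\leq f(\ind(q))$ for all quadratic forms $q$.
\end{corollary}

\begin{remark}
For $s\geq 3$ the exponential growth in $\ell$ of the bound $2^b$ cannot be improved, apart from the constant in the exponent.
Let $K'$ be obtained from $K$ by adjoining square roots of all the $x_{i,j}$, and let $\Gamma$ permute these roots as it permutes the variables.
Then $q$ is hyperbolic over $K'$, and by Springer's theorem also over $(K')^{\Gamma}$. The last field has degree $2^{s\ell}$ over $F$.
\end{remark}

\begin{remark}
The construction makes sense for $s=1$, but then $\tilde q$ is a scaled Pfister form and $q$ is split by $F(\sqrt{\prod_i x_{i,1}}\,)$.
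We do not know whether $\ind(q)=2$ implies $\md(q)=2$ for all forms $q$.
\end{remark}

\section{Torsors under split groups.}

\begin{theorem}\label{torsors}
Let $s\geq 2$ and let $\ell$ be an odd prime, with $\ell\geq 29$ if $s=2$. Let $G$ be a split simple group over $F$ of type $B_n$ or $D_n$,
of any isogeny type, with $2n\geq(2^{s+1}-2)^{\ell}$. Then there is a $G$-torsor over $F$ that has a zero-cycle of degree $2^s$ and on which
the least degree of a closed point is $2^s\ell$.
\end{theorem}
\begin{proof}
We use the standard description of the Galois cohomology of orthogonal and spin groups \cite[Chapter~VII]{kmrt}.
Add hyperbolic planes to $q$ to reach dimension $2n$, and in type $B_n$ add also the form $\langle 1\rangle$. Denote the result by $Q$.
Let $Q_0$ be the split form obtained in the same way from a hyperbolic form in place of $q$. By Proposition \ref{upper}, $Q$ and $Q_0$ have the same
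discriminant and the same Clifford invariant. So $Q$ defines a class in $H^1(F,\SO(Q_0))$, and this class lifts to a class $\xi\in H^1(F,\Spin(Q_0))$.
The group $G$ is a central quotient of $\Spin(Q_0)$. Let $X$ be the $G$-torsor induced by $\xi$.

We claim that $X$ has a point over a finite extension $M/F$ if and only if $M$ splits $q$. If $q_M$ is hyperbolic, then $\xi_M$ has trivial image in
$H^1(M,\SO(Q_0))$. The spinor norm of the isotropic form $Q_0$ is surjective, so $\xi_M$ is itself trivial, and $X(M)\neq\emptyset$.
Conversely, if $X(M)\neq\emptyset$, then $\xi_M$ has trivial image in the cohomology of the adjoint group. Hence $\SO(Q)$ is split over $M$, and $Q_M$ has Witt index $n$.
Since the discriminants agree, $Q_M\cong(Q_0)_M$. By Witt cancellation, $q_M$ is hyperbolic.

Thus the residue field of every closed point of $X$ splits $q$, and every splitting field of $q$ contains such a residue field.
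So the degrees of the closed points have greatest common divisor $\ind(q)$ and minimum $\md(q)$. It remains to apply Theorem \ref{main}.
\end{proof}

\end{document}
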